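\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem 6.1}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Ovaloids with Prescribed Affine Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

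\begin{abstract}
We solve the equiaffine form of Yau's problem on closed hypersurfaces of prescribed mean curvature for all functions with a positive limit at infinity. Every smooth function on $\R^{n+1}$, $n\geq 2$, which tends to a positive constant or to $+\infty$ is the affine mean curvature of a smooth closed strictly convex hypersurface. No sign, symmetry, monotonicity or barrier condition is needed. The proof combines an a priori estimate with a min-max theory for the affine area.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

An \textit{ovaloid} is a smooth closed hypersurface of $\R^{n+1}$ which bounds a convex body $K$ and has positive Gauss curvature $\kappa$. Its \textit{affine area}
\[
\cA(K)=\int_{\partial K}\kappa^{1/(n+2)}\,dS
\]
is invariant under volume preserving affine maps. The first variation of $\cA$ is given by the \textit{affine mean curvature} $H$, the mean of the eigenvalues of the affine shape operator. We choose the sign so that $H=1$ on the unit sphere. By a classical theorem going back to Blaschke, the only ovaloids with constant $H$ are the ellipsoids, see \cite{Bl,LSZH}.

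Problem 59 in Yau's list \cite{Yau} asks for conditions on a function $f$ on $\R^3$ which ensure that there is a closed surface, of given genus, whose mean curvature or Gauss curvature is the restriction of $f$. For the Euclidean curvatures there is a large literature, which includes the results for star-shaped hypersurfaces between two barriers \cite{TrW,Ol,CNS}, the variational approach of Tso \cite{Tso}, and min-max constructions \cite{ZZ,Ma}. In equiaffine geometry the problem is to find an ovaloid satisfying
\begin{equation}\label{eq:main}
H(x)=f(x)\quad\text{for all } x\in\partial K.
\end{equation}
This is a fully nonlinear elliptic equation of fourth order, so there is no comparison principle and barriers are of no use. Moreover, its left hand side is invariant under a non-compact group which can make an ovaloid arbitrarily long and thin. The prescribed affine mean curvature equation is well studied for graphs with boundary conditions, but we know of no general existence theorem for closed hypersurfaces.

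\subsection{Prescribing the affine mean curvature}

We prove:

\begin{mainthm}
Let $n\geq 2$ and suppose that $f\in C^\infty(\R^{n+1})$ satisfies $\lim_{|x|\to\infty}f(x)=c$ for some $c\in(0,+\infty]$. Then there exists an ovaloid whose affine mean curvature is the restriction of $f$.
\end{mainthm}

The function $f$ is arbitrary on any given compact set, and it may approach its limit in any manner. Neither the existence nor the positivity of the limit can be dropped, see Remark \ref{rmk:sharp}.

The solutions of \eqref{eq:main} are the critical points of
\begin{equation}\label{eq:J}
\cJ_f(K)=\cA(K)-a\int_K f\,dx,\qquad a=\frac{n(n+1)}{n+2}.
\end{equation}
This functional is not concave, and for finite $c$ it need not attain its supremum. Our main tool is a continuous map $T$, defined on convex bodies, which increases $\cJ_f$ and gains regularity. To define $T(K)$ we construct a strictly concave functional which lies below $\cJ_f$ and touches it at $K$, and we maximise it. The maximiser is found by the continuity method, using an a priori estimate which holds in all dimensions (Section \ref{sec:est}). The estimate depends on $f$ only through $\sup|f|$. It is therefore uniform over all affine images of $f$, and this allows us to show that a sequence of almost critical bodies can degenerate only at one value of $\cJ_f$, namely that of the ellipsoids with $H=c$. A degree argument on the space of ellipsoids then produces a solution.

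The estimate also shows that ovaloids of unit volume with bounded affine mean curvature have pinched principal curvatures after a volume preserving affine map, see Corollary \ref{cor:compact}.

\subsection{Related work}

The variational theory of the affine area was developed by Calabi \cite{Cal} and by Trudinger--Wang \cite{TW1,TW2,TW3}. The second boundary value problem for graphs of prescribed affine mean curvature was solved in \cite{TW3}, and under weaker assumptions by Chau--Weinkove \cite{CW} and Le \cite{Le}. From \cite{TW1,TW2} we take the method of treating the equation as a system, bounding the determinant by the maximum principle, and then applying the theories of Caffarelli and Caffarelli--Guti\'errez. Lemma \ref{lem:det} is a global version of their determinant bounds. In those papers the functional is concave, because the competitors are graphs and $f$ does not depend on the height.

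Maximising a touching concave minorant is a standard device in optimisation \cite{HL}, and our map $T$ is also related to the time step of Almgren--Taylor--Wang \cite{ATW}. Linking by means of a barycentre map, combined with an analysis of the problem at infinity, is familiar from scalar field equations \cite{BL}. Guang--Li--Wang \cite{GLW} used the topology of spaces of ellipsoids, together with a flow, to solve the supercritical $L_p$-Minkowski problem.

\section{Preliminaries}

Throughout, $n\geq 2$, the unit sphere of $\R^{n+1}$ is denoted by $S$, and $\Ball_r$ is the closed ball of radius $r$ about the origin. Integrals over $S$ and the covariant derivative $\nabla$ refer to the round metric, and we sum over repeated indices in an orthonormal frame. Besides the constant $a$ of \eqref{eq:J} we use
\[
\theta=\frac{1}{n+2},\qquad \gamma=\frac{n(n+2)}{2},
\]
so that $2\theta\gamma=n$ and $a=n-n\theta$.

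\subsection{The gauge function}

A convex body is called \textit{regular} if its boundary is of class $C^2$ and has positive Gauss curvature. If the origin is an interior point of a convex body $K$, then $\partial K=\{\sigma/u(\sigma):\sigma\in S\}$ for a positive function $u$ on $S$, the \textit{gauge function} of $K$. Its extension to $\R^{n+1}$ as a homogeneous function of degree one is convex.

For $R>1$ let $\cG_R$ be the set of gauge functions of convex bodies with $\Ball_{1/R}\subset K\subset \Ball_R$. It is a compact convex subset of $C^0(S)$ containing the constant $1$, and its elements satisfy $R^{-1}\leq u\leq R$ and $|\nabla u|\leq R$. We write
\[
B[u]_{ij}=\nabla_i\nabla_ju+u\,\delta_{ij},\qquad D=\det B[u].
\]
The body is regular if and only if $u\in C^2(S)$ and $B[u]>0$. In this case $B^{ij}$ denotes the inverse of $B=B[u]$ and $U^{ij}=DB^{ij}$. If $u$ is smooth, then $\nabla_kB_{ij}$ is totally symmetric and hence $\nabla_iU^{ij}=0$. Since
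\[
\kappa=\frac{u^{n+2}D}{(u^2+|\nabla u|^2)^{(n+2)/2}},\qquad dS=\frac{(u^2+|\nabla u|^2)^{1/2}}{u^{n+1}}\,d\sigma,
\]
we have
\begin{equation}\label{eq:Jgauge}
\cA(K)=\int_S D^\theta u^{-n},\qquad \int_Kf\,dx=\int_S\int_0^{1/u(\sigma)}f(r\sigma)r^n\,dr\,d\sigma.
\end{equation}

\subsection{The affine area}

We refer to \cite{LSZH} for the facts in this subsection. If an ovaloid moves with outward normal speed $\psi$, then the derivative of $\cA$ is $a\int_{\partial K}H\psi\,dS$. Comparing with the derivative of \eqref{eq:Jgauge} gives
\begin{equation}\label{eq:H}
U^{ij}B[w]_{ij}=nD^\theta u^{-n-1}-aHu^{-n-2},\qquad\text{where}\quad w=\theta D^{\theta-1}u^{-n}.
\end{equation}
If $\Phi$ is a volume preserving affine map, then $\cJ_f(\Phi K)=\cJ_{f\circ\Phi}(K)$.

\begin{thm}\label{thm:classical}
\begin{itemize}
\item[(i)] Every regular body satisfies $\cA(K)\leq c_n|K|^{n/(n+2)}$, where $|K|$ is the volume and $c_n$ is the constant for which ellipsoids give equality.
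\item[(ii)] An ovaloid of constant affine mean curvature is an ellipsoid.
\end{itemize}
\end{thm}

For a constant $c>0$, the value of $\cJ_c$ on an ellipsoid of volume $V$ is
\[
h(V)=c_nV^{n/(n+2)}-acV.
\]
The function $h$ is strictly concave and increases from $0$ to its maximum $\mu_c>0$, attained at a volume $V_c$. An ellipsoid with $H=c$ is critical for $\cJ_c$ under scaling, so it has volume $V_c$ and $\cJ_c=\mu_c$.

\subsection{Affine normalisation}\label{sub:norm}

Let $\cE$ be the set of pairs $e=(y,P)$, where $y\in\R^{n+1}$ and $P$ is a positive definite symmetric matrix of determinant one. It is homeomorphic to a Euclidean space. We put $\Phi_e(x)=y+Px$ and $e_0=(0,\mathrm{Id})$.

The \textit{position} $e(K)\in\cE$ of a convex body is the pair for which $y$ is the centroid of $K$ and $P^2$ is proportional to $\int_K(x-y)\otimes(x-y)\,dx$. It is continuous in the Hausdorff topology. The body $\Phi_{e(K)}^{-1}K$ has position $e_0$, and such bodies are called \textit{normalised}. A normalised body lies between two balls about the origin whose radii have ratio $n+1$, see \cite{KLS}. Hence for $0<V_1\leq V_2$ there is $R=R(n,V_1,V_2)$ such that the gauge functions of normalised bodies with volume in $[V_1,V_2]$ belong to $\cG_R$.

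\begin{lem}\label{lem:escape}
Suppose $e_k\in\cE$ leaves every compact set. After passing to a subsequence, $|\Phi_{e_k}|\to\infty$ locally uniformly on $\R^{n+1}\setminus\Pi$, where $\Pi$ is a hyperplane or empty.
\end{lem}

\begin{proof}
Write $e_k=(y_k,P_k)$. If $P_k$ is bounded, then $|y_k|\to\infty$ and we take $\Pi=\emptyset$. Otherwise we may assume that the largest eigenvalue $\lambda_k$ of $P_k$ tends to infinity. If $\xi_k$ is a corresponding unit eigenvector, then
$\langle\Phi_{e_k}(x),\xi_k\rangle=\lambda_k(\langle x,\xi_k\rangle+t_k)$ for some $t_k\in\R$. We may assume $\xi_k\to\xi$ and $t_k\to t\in[-\infty,\infty]$, and we take $\Pi=\{x:\langle x,\xi\rangle+t=0\}$.
\end{proof}

\subsection{Monge--Amp\`ere equations}

In the next theorem, (i) and (iii) are due to Caffarelli \cite{Ca1,Ca2}. Part (ii) is the H\"older estimate of Caffarelli--Guti\'errez \cite{CG}; for the form with a right hand side see \cite{GN,TW4}.

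\begin{thm}\label{thm:MA}
Let $X$ be a convex function on an open ball $\Omega\subset\R^n$ with $\lambda^{-1}\leq\det(X_{ij})\leq\lambda$ in the sense of Aleksandrov.
\begin{itemize}
\item[(i)] If the set where $X$ agrees with a supporting affine function contains more than one point, then it has no extreme point in $\Omega$.
\end{itemize}
Suppose in addition that $X$ is smooth and $\Omega'\Subset\Omega$. Allow the constants below to depend on $n,\lambda,\Omega,\Omega'$ and on the Lipschitz constant and the modulus of strict convexity of $X$.
\begin{itemize}
\item[(ii)] There are $\alpha\in(0,1)$ and $C$ such that every smooth function $W$ satisfies
\[
\|W\|_{C^\alpha(\Omega')}\leq C\sup_\Omega\left(|W|+|X^{ij}W_{ij}|\right),
\]
where $(X^{ij})$ is the cofactor matrix of the Hessian $(X_{ij})$.
\item[(iii)] The norm $\|X_{ij}\|_{C^\alpha(\Omega')}$ is bounded in terms of $\|\det(X_{ij})\|_{C^\alpha(\Omega)}$.
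\end{itemize}
\end{thm}

\section{A priori estimates}\label{sec:est}

In this section $u\in\cG_R$ is smooth with $B[u]>0$, and $m$ is a smooth positive function on $S$. We put $w=mD^{\theta-1}$ and assume that
\begin{equation}\label{eq:hyp}
|\log m|+|\nabla\log m|\leq N,\qquad |U^{ij}B[w]_{ij}|\leq N(1+D^\theta).
\end{equation}
The letter $C$ denotes positive constants which depend only on $n$, $R$ and $N$.

\subsection{The determinant}

\begin{lem}\label{lem:det}
We have $C^{-1}\leq D\leq C$.
\end{lem}

\begin{proof}
Consider the elliptic operator
\[
\cL\psi=B^{ij}\left(\nabla_i\nabla_j\psi+2u^{-1}\nabla_iu\,\nabla_j\psi\right),
\]
which satisfies
\begin{equation}\label{eq:L}
B^{ij}B[u\psi]_{ij}=u\,\cL\psi+n\psi.
\end{equation}
Let $z=w/u$. Since $Dw=mD^\theta$, it follows from \eqref{eq:hyp} and \eqref{eq:L} that
\begin{equation}\label{eq:Lz}
|\cL z|\leq Cz(1+D^{-\theta}).
\end{equation}

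For the lower bound take $\psi=1/u$. By \eqref{eq:L} we have $u\,\cL\psi=\tr B^{-1}-n/u$. Let $\beta\in(0,1)$. At a maximum point of $\log z+\beta\psi$ we have $\nabla\log z=-\beta\nabla\psi$, and therefore
\begin{align*}
0&\geq\frac{\cL z}{z}-\beta^2B^{ij}\nabla_i\psi\nabla_j\psi+\beta\cL\psi\\
&\geq\beta\left(R^{-1}-C\beta\right)\tr B^{-1}-C(1+D^{-\theta}).
\end{align*}
We fix $\beta$ small and use $\tr B^{-1}\geq nD^{-1/n}$ to obtain $D^{-1/n}\leq C(1+D^{-\theta})$. As $\theta<1/n$, this gives $D\geq C^{-1}$, and so $z\leq C$, at the maximum point. Since $\psi$ is bounded, $z\leq C$ everywhere, that is, $D\geq C^{-1}$ on $S$. Now \eqref{eq:Lz} reads $|\cL z|\leq Cz$.

For the upper bound take $\chi=\frac12(u^2+|\nabla u|^2)$. We have $\nabla_i\chi=B_{ik}\nabla_ku$. Using the symmetry of $\nabla B$ we get
\[
\nabla_i\nabla_j\chi=\nabla_ku\,\nabla_kB_{ij}+B_{ik}B_{kj}-uB_{ij},
\]
and hence
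\[
\cL\chi=\langle\nabla\log D,\nabla u\rangle+\tr B-nu+2u^{-1}|\nabla u|^2.
\]
Let again $\beta\in(0,1)$. At a minimum point of $\log z-\beta\chi$ we have $\nabla\log z=\beta B\nabla u$. Since $(1-\theta)\log D=\log m-\log u-\log z$, at this point
\[
\langle\nabla\log D,\nabla u\rangle\geq-C-C\beta\tr B.
\]
Consequently
\[
0\leq\cL\log z-\beta\cL\chi\leq\frac{\cL z}{z}-\beta\cL\chi\leq C-\beta(1-C\beta)\tr B.
\]
For small $\beta$ this bounds $\tr B$, and hence $D$, at the minimum point. Thus $z\geq C^{-1}$ there and, $\chi$ being bounded, everywhere. This is the upper bound for $D$.
\end{proof}

\subsection{Second derivatives}

\begin{ppn}\label{ppn:est}
There is $\alpha=\alpha(n,R,N)\in(0,1)$ such that
\[
\|u\|_{C^{2,\alpha}}\leq C\quad\text{and}\quad B[u]\geq C^{-1}\mathrm{Id}.
\]
For every $p<\infty$ the norm $\|w\|_{W^{2,p}}$ is bounded in terms of $n,R,N,p$.
\end{ppn}

\begin{proof}
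Extend $u$ and $w$ homogeneously with degree one and put $X(x)=u(x,1)$ and $W(x)=w(x,1)$ for $x\in\R^n$. At corresponding points,
\[
\det(X_{ij})=(1+|x|^2)^{-\frac{n+2}{2}}D,\qquad X^{ij}W_{ij}=(1+|x|^2)^{-\frac{n+2}{2}}U^{ij}B[w]_{ij}.
\]
The second identity is the derivative of the first in the direction of $w$.

We claim that $X$ has a modulus of strict convexity on the ball $|x|<4$ which depends only on $n,R,N$. Otherwise, by Lemma \ref{lem:det} and compactness, we find a convex limit function $X_\infty$ on all of $\R^n$ which is not strictly convex and whose Monge--Amp\`ere measure has a density locally bounded above and away from zero. By Theorem \ref{thm:MA}(i), applied on large balls, some contact set of $X_\infty$ has no extreme point, and so it contains a line. But a convex function on $\R^n$ which is affine along a line has its gradient image in a hyperplane. Its Monge--Amp\`ere measure then vanishes, a contradiction.

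By Lemma \ref{lem:det} and \eqref{eq:hyp}, both $W$ and $X^{ij}W_{ij}$ are bounded on this ball. Theorem \ref{thm:MA}(ii) gives a H\"older bound for $w$, and hence for $D=(m/w)^{1/(1-\theta)}$. Theorem \ref{thm:MA}(iii) then bounds $u$ in $C^{2,\alpha}$. The same argument applies in all rotated charts, so the bound holds on $S$. The lower bound for $B[u]$ follows from that for $D$. Finally, $U^{ij}$ is now uniformly elliptic and H\"older continuous, and the Calder\'on--Zygmund estimate bounds $w$ in $W^{2,p}$.
\end{proof}

Applying this to \eqref{eq:H}, with $m=\theta u^{-n}$, we obtain:

\begin{cor}\label{cor:compact}
Suppose an ovaloid encloses volume one and satisfies $|H|\leq N$. Then, after a volume preserving affine map, all its principal curvatures lie in $[C^{-1},C]$, where $C=C(n,N)$.
\end{cor}

\section{A concave variational problem}

\subsection{A minorant of the affine area}

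Fix $R>1$ and $M\geq a$, and let $\delta=1/(2\gamma R)$. For $u_0\in\cG_R$ consider the convex open set
\[
\cU(u_0)=\left\{u\in C^2(S):\ B[u]>0,\ \sup|u-u_0|<\delta\right\}.
\]
It is contained in $\cG_{2R}$. For $u\in\cU(u_0)$ we define
\[
\ell=u_0^{-\gamma}-\gamma u_0^{-\gamma-1}(u-u_0),\qquad \cA_0(u)=\int_SD^\theta\ell^{2\theta}.
\]
By the choice of $\delta$, the function $\ell u_0^\gamma$ takes values in $[\frac12,\frac32]$. Since $\ell$ is the tangent line at $u_0$ to the convex function $u\mapsto u^{-\gamma}$, we have $\ell^{2\theta}\leq u^{-n}$. Hence, writing $\cA(u)$ for the affine area of the body with gauge function $u$,
\begin{equation}\label{eq:minorant}
\cA_0(u)\leq\cA(u).
\end{equation}
If $u_0$ is the gauge function of a regular body, then $\cA_0$ and $\cA$ have the same value and the same derivative at $u_0$.

The functional $\cA_0$ is concave. Indeed, $n\theta+2\theta=1$, so its integrand $(D^{1/n})^{n\theta}\ell^{2\theta}$ is a weighted geometric mean of the concave function $D^{1/n}$ and the affine function $\ell$.

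\begin{defn}
A function $q:S\times[-\delta,\delta]\to[-M,M]$ is called \textit{admissible} if it is continuous and non-decreasing in the second variable.
\end{defn}

For admissible $q$ and $\Lambda>0$ we put $Q(\sigma,s)=\int_0^sq(\sigma,t)\,dt$ and
\[
\cF(u)=\cA_0(u)-\int_S\left(Q(\sigma,u-u_0)+\frac\Lambda2(u-u_0)^2\right).
\]
This is a strictly concave functional on $\cU(u_0)$, so a critical point is its unique maximiser. With $w=\theta D^{\theta-1}\ell^{2\theta}$, the function $u$ is critical if and only if
\begin{equation}\label{eq:weak}
\int_SwU^{ij}B[\eta]_{ij}=\int_S\left(nu_0^{-\gamma-1}\ell^{2\theta-1}D^\theta+q(\sigma,u-u_0)+\Lambda(u-u_0)\right)\eta
\end{equation}
for all $\eta\in C^2(S)$. If $u$ and $w$ are smooth, this says
\begin{equation}\label{eq:EL}
U^{ij}B[w]_{ij}=nu_0^{-\gamma-1}\ell^{2\theta-1}D^\theta+q(\sigma,u-u_0)+\Lambda(u-u_0).
\end{equation}

\subsection{Existence of the maximiser}

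\begin{ppn}\label{ppn:max}
There are positive constants $\Lambda,C,\alpha$, depending only on $n,R,M$, with the following property. For every $u_0\in\cG_R$ and every admissible $q$, the functional $\cF$ has a unique maximiser $v\in\cU(u_0)$, and
\begin{equation}\label{eq:bounds}
\sup|v-u_0|\leq\delta/2,\qquad\|v\|_{C^{2,\alpha}}\leq C,\qquad B[v]\geq C^{-1}\mathrm{Id}.
\end{equation}
The associated function $w$ lies in $W^{2,p}$ for all $p<\infty$, and \eqref{eq:EL} holds almost everywhere. The map $(u_0,q)\mapsto v$ is continuous from the uniform topology to $C^2(S)$.
\end{ppn}

\begin{proof}
Suppose first that $u_0$ and $q$ are smooth and that $B[u_0]>0$. Let $v\in\cU(u_0)$ be a smooth solution of \eqref{eq:EL}. Then $\cF(v)\geq\cF(u_0)>0$. The body with gauge function $v$ lies in $\Ball_{2R}$, so \eqref{eq:minorant} and Theorem \ref{thm:classical}(i) give
\[
\Lambda\int_S(v-u_0)^2\leq C_1,
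\]
where $C_1$ depends only on $n,R,M$. As $|\nabla(v-u_0)|\leq3R$, we also have $\sup|v-u_0|^{n+2}\leq C_2\int_S(v-u_0)^2$ with $C_2=C_2(n,R)$. We now fix $\Lambda$ so large that these inequalities imply $\sup|v-u_0|\leq\delta/2$. The hypotheses \eqref{eq:hyp} hold for $v$, with $m=\theta\ell^{2\theta}$ and with $N$ depending only on $n,R,M$. Proposition \ref{ppn:est} yields \eqref{eq:bounds} and bounds $w$ in $W^{2,p}$.

To find a solution, consider for $t\in[0,1]$ the data
\[
u_t=1-t+tu_0\in\cG_R,\qquad q_t=tq-(1-t)a,
\]
in place of $u_0$ and $q$. Let $I$ be the set of $t$ for which \eqref{eq:EL} has a smooth solution in $\cU(u_t)$. We have $0\in I$, since for $t=0$ and $v=1$ the two sides of \eqref{eq:EL} are $n\theta$ and $n-a$.

The set $I$ is closed. Indeed, \eqref{eq:bounds} holds uniformly for $t\in I$, so the coefficients and the right hand side of \eqref{eq:EL} are bounded in $C^\alpha$. The Schauder estimates bound $w$ in $C^{2,\alpha}$. Then $D=(\theta\ell^{2\theta}/w)^{1/(1-\theta)}$ is bounded in $C^{2,\alpha}$ and $v$ in $C^{4,\alpha}$, and iterating gives bounds on all derivatives.

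The set $I$ is also open. Regard \eqref{eq:EL} as a fourth order equation for $v$. Its linearisation at a solution has principal symbol $(\theta-1)wD(B^{ij}\xi_i\xi_j)^2$, so it is elliptic. It is the Hessian of $\cF$, so it is formally self-adjoint and at most $-\Lambda$ as a quadratic form on $L^2(S)$. Hence it is an isomorphism $C^{4,\alpha}\to C^\alpha$, and the implicit function theorem and elliptic regularity apply. Thus $1\in I$.

Arbitrary data $(u_0,q)$ are uniform limits of data of the kind just treated: mollify over the rotation group and in the variable $s$, and take a convex combination of the gauge function with $1$. By the uniform bounds, a subsequence of the solutions converges in $C^2$, and the functions $w$ converge uniformly and weakly in $W^{2,p}$. The limit satisfies \eqref{eq:bounds}, \eqref{eq:weak} and \eqref{eq:EL}, so it is the unique maximiser. Continuity in the data follows in the same way from \eqref{eq:bounds}, \eqref{eq:weak} and uniqueness.
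\end{proof}

\section{The ascent map}

In this section $f$ is smooth and bounded. We fix $0<V_1\leq V_2$ and denote by $\cK$ the space of regular bodies with volume in $[V_1,V_2]$, equipped with the Hausdorff topology. We take $R$ as in \S\ref{sub:norm}, put $M=a(2R)^{n+2}(1+\sup|f|)$, and take $\Lambda$ from Proposition \ref{ppn:max}.

\subsection{Construction}

Let $K\in\cK$ and $\Phi=\Phi_{e(K)}$, and let $u_0\in\cG_R$ be the gauge function of $\Phi^{-1}K$. For $u\in\cU(u_0)$ let $K_u$ be the image under $\Phi$ of the body with gauge function $u$. We put
\[
\varphi(\sigma,t)=-a\,t^{-n-2}f(\Phi(\sigma/t)).
\]
By \eqref{eq:Jgauge},
\[
a\int_{K_u}f\,dx-a\int_Kf\,dx=\int_S\int_{u_0(\sigma)}^{u(\sigma)}\varphi(\sigma,t)\,dt\,d\sigma.
\]
We replace $\varphi$ by its monotone envelope,
\begin{equation}\label{eq:q}
q(\sigma,s)=\begin{cases}\max_{0\leq t\leq s}\varphi(\sigma,u_0(\sigma)+t),& 0\leq s\leq\delta,\\[2pt]
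\min_{s\leq t\leq0}\varphi(\sigma,u_0(\sigma)+t),&-\delta\leq s\leq0.\end{cases}
\end{equation}
This function is admissible, $q(\sigma,0)=\varphi(\sigma,u_0)$, and $\int_0^s\varphi(\sigma,u_0+t)\,dt\leq Q(\sigma,s)$ for both signs of $s$. Together with \eqref{eq:minorant} this gives
\begin{equation}\label{eq:touch}
\cJ_f(K_u)-\cJ_f(K)\geq\cF(u)-\cF(u_0)+\frac\Lambda2\int_S(u-u_0)^2.
\end{equation}
Moreover, $u\mapsto\cJ_f(K_u)$ and $\cF$ have the same derivative at $u_0$.

\begin{defn}
Let $v$ be the maximiser of $\cF$. For $s\in[0,1]$ we put $T_s(K)=K_{(1-s)u_0+sv}$. We call $T=T_1$ the \textit{ascent map}.
\end{defn}

\begin{lem}\label{lem:T}
The bodies $T_s(K)$ are regular and depend continuously on $(s,K)\in[0,1]\times\cK$. We have $T_0(K)=K$ and $\cJ_f(T_sK)\geq\cJ_f(K)$, as well as
\begin{equation}\label{eq:gain}
\cJ_f(TK)-\cJ_f(K)\geq\frac\Lambda2\int_S(v-u_0)^2.
\end{equation}
\end{lem}

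\begin{proof}
The data $\Phi$, $u_0$ and $q$ depend continuously on $K$, so the first statement follows from Proposition \ref{ppn:max}. By concavity, $\cF\geq\cF(u_0)$ on the segment from $u_0$ to $v$. The inequalities now follow from \eqref{eq:touch}.
\end{proof}

\subsection{Critical and almost critical bodies}

We call $K\in\cK$ \textit{critical} for $\cJ_f$ if the derivative of $u\mapsto\cJ_f(K_u)$ vanishes at $u_0$.

\begin{lem}\label{lem:reg}
If $K$ is critical for $\cJ_f$, then $\partial K$ is an ovaloid with $H=f$.
\end{lem}

\begin{proof}
The function $u=u_0$ is a critical point of $\cF$ and hence equals the maximiser. By Proposition \ref{ppn:max}, we have $u\in C^{2,\alpha}$, and the function $w=\theta D^{\theta-1}u^{-n}$ lies in $W^{2,p}$ and satisfies
\[
U^{ij}B[w]_{ij}=nD^\theta u^{-n-1}+\varphi(\sigma,u).
\]
The coefficients and the right hand side are in $C^\alpha$. Hence $w\in C^{2,\alpha}$, so that $D\in C^{2,\alpha}$ and $u\in C^{4,\alpha}$. Iterating, $u$ is smooth. Comparing with \eqref{eq:H} shows $H=f$.
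\end{proof}

\begin{ppn}\label{ppn:PS}
Suppose the bodies $K_k\in\cK$ satisfy $\cJ_f(TK_k)-\cJ_f(K_k)\to0$.
\begin{itemize}
\item[(i)] If $e(K_k)$ has a convergent subsequence, then a subsequence of $K_k$ converges to a body bounded by an ovaloid with $H=f$.
\item[(ii)] If $e(K_k)$ leaves every compact set and $f$ has a limit $c\in(0,\infty)$ at infinity, then $\cJ_f(TK_k)\to\mu_c$.
\end{itemize}
\end{ppn}

\begin{proof}
Let $\Phi_k,u_k,\varphi_k,q_k,v_k$ be the objects $\Phi,u_0,\varphi,q,v$ associated to $K_k$. By \eqref{eq:bounds} and \eqref{eq:gain} we may assume that $v_k\to u$ in $C^2$ and $u_k\to u$ uniformly, where $B[u]>0$. The body $K_\infty$ with gauge function $u$ is normalised and belongs to $\cK$.

Passing to a further subsequence, $f\circ\Phi_k$ converges to a smooth function $f_\infty$, locally uniformly off a set $\Pi$ which is empty or a hyperplane. In case (i) we have $\Phi_k\to\Phi_\infty$ and $f_\infty=f\circ\Phi_\infty$. In case (ii) we have $f_\infty=c$ by Lemma \ref{lem:escape}.

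Since $K_\infty$ is strictly convex, $\sigma/u(\sigma)\notin\Pi$ for almost every $\sigma$. By \eqref{eq:q}, the number $q_k(\sigma,v_k(\sigma)-u_k(\sigma))$ is the value of $\varphi_k(\sigma,\cdot)$ at a point between $u_k(\sigma)$ and $v_k(\sigma)$. Therefore
\[
q_k(\sigma,v_k-u_k)\to-a\,u^{-n-2}f_\infty(\sigma/u)
\]
almost everywhere, and these functions are bounded by $M$. We may thus pass to the limit in the equation \eqref{eq:weak} satisfied by $v_k$. As $\ell\to u^{-\gamma}$, we obtain
\[
\int_S\theta D^{\theta-1}u^{-n}U^{ij}B[\eta]_{ij}=\int_S\left(nD^\theta u^{-n-1}-a\,u^{-n-2}f_\infty(\sigma/u)\right)\eta
\]
for all $\eta\in C^2(S)$. This says that $K_\infty$ is critical for $\cJ_{f_\infty}$. By Lemma \ref{lem:reg}, its boundary is an ovaloid with $H=f_\infty$.

In case (i), the body $\Phi_\infty K_\infty$ is the required limit. In case (ii), $K_\infty$ is an ellipsoid with $H=c$, by Theorem \ref{thm:classical}(ii). Since $v_k\to u$ in $C^2$, dominated convergence gives $\cJ_f(TK_k)\to\cJ_c(K_\infty)=\mu_c$. The argument applies to every subsequence, so the whole sequence converges.
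\end{proof}

\section{Existence}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $n\geq 2$ and suppose that $f\in C^\infty(\R^{n+1})$ satisfies $\lim_{|x|\to\infty}f(x)=c$ for some $c\in(0,+\infty]$. Then there exists an ovaloid whose affine mean curvature is the restriction of $f$.
\end{thm}

For $\varepsilon>0$ let $\cK_\varepsilon$ be the space of regular bodies with $\cJ_f\geq\varepsilon$. The hypothesis implies that there are positive constants $C$ and $c'$ such that
\[
\int_Kf\,dx\geq-C|K|\quad\text{and}\quad\int_Kf\,dx\geq c'|K|-C
\]
for all $K$. By Theorem \ref{thm:classical}(i), it follows that $\cJ_f$ is bounded above and that the volumes of the bodies in $\cK_\varepsilon$ lie in an interval $[V_1,V_2]\subset(0,\infty)$. We use this interval to define $\cK$ and $R$.

\begin{proof}[Proof for $c=+\infty$]
Small balls have $\cJ_f>0$, so we may choose $\varepsilon$ with $\cK_\varepsilon\neq\emptyset$. On $\cK_\varepsilon$ the integrals $\int_Kf\,dx$ are bounded above. Each $K\in\cK_\varepsilon$ contains $\Phi_{e(K)}\Ball_{1/R}$, and $f$ is bounded below. Hence Lemma \ref{lem:escape} and Fatou's lemma show that $e(K)$ stays in a compact subset of $\cE$. Choose a closed ball $\Ball_\rho$ containing all the sets $\Phi_{e(K)}\Ball_{2R}$, and a bounded smooth function $\tilde f$ which equals $f$ on $\Ball_\rho$.

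Let $T$ be the ascent map of $\tilde f$, and let $K_k\in\cK_\varepsilon$ be a maximising sequence for $\cJ_f$. The bodies $K_k$ and $TK_k$ lie in $\Ball_\rho$, so $\cJ_{\tilde f}$ agrees with $\cJ_f$ on them. By Lemma \ref{lem:T} we get $\cJ_{\tilde f}(TK_k)-\cJ_{\tilde f}(K_k)\to0$. Proposition \ref{ppn:PS}(i) gives an ovaloid in $\Ball_\rho$ with $H=\tilde f=f$.
\end{proof}

\begin{proof}[Proof for $c<+\infty$]
Now $f$ is bounded. Choose $V_*\in(0,V_c)$ so small that
\[
2\varepsilon:=c_nV_*^{n/(n+2)}-aV_*\sup|f|>0.
\]
Every ellipsoid of volume $V_*$ has $\cJ_f\geq2\varepsilon$, and $h\geq2\varepsilon$ on $[V_*,V_c]$. By Lemma \ref{lem:T}, the maps $T_s$ send $\cK_\varepsilon$ into itself, so they can be iterated.

Suppose that \eqref{eq:main} has no solution. Then Proposition \ref{ppn:PS} shows that every sequence in $\cK_\varepsilon$ has the following property:
\begin{equation}\label{eq:alt}
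\begin{gathered}
\text{if }\ \cJ_f(TK_k)-\cJ_f(K_k)\to0,\ \text{ then}\\
e(K_k)\text{ leaves every compact set and }\cJ_f(TK_k)\to\mu_c.
\end{gathered}
\end{equation}
A maximising sequence satisfies the assumption in \eqref{eq:alt}, and so $\sup\cJ_f=\mu_c$. Let
\[
\mu_0=\sup\left\{\cJ_f(K):K\in\cK_\varepsilon,\ e(K)=e_0\right\}.
\]
We have $\mu_0<\mu_c$. Otherwise there would be a maximising sequence for $\cJ_f$ with $e(K_k)=e_0$, contrary to \eqref{eq:alt}.

Identify $\cE$ with a Euclidean space $\R^d$ so that $e_0$ is the origin. Let $E(e,V)$ be the ellipsoid of position $e$ and volume $V$. By Lemma \ref{lem:escape}, we have $f\circ\Phi_e\to c$ in $L^1_{\mathrm{loc}}$ as $|e|\to\infty$. Hence there is $\rho>0$ such that
\[
|\cJ_f(E(e,V))-h(V)|<\min\{\varepsilon,\mu_c-\mu_0\}
\]
whenever $|e|\geq\rho$ and $V\in[V_*,V_c]$. Choose a continuous function $\nu:[0,2\rho]\to[V_*,V_c]$ with $\nu=V_*$ on $[0,\rho]$ and $\nu(2\rho)=V_c$. On the disc $Z=\{|e|\leq2\rho\}$ define
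\[
\Sigma:Z\to\cK_\varepsilon,\qquad\Sigma(e)=E(e,\nu(|e|)).
\]
The position of $\Sigma(e)$ is $e$, and $\cJ_f\circ\Sigma>\mu_0$ on $\partial Z$.

Let $k\geq1$. Concatenating the homotopies $T_s\circ T^j\circ\Sigma$ for $0\leq j<k$, we join $\Sigma$ to $T^k\circ\Sigma$. During this homotopy $\cJ_f$ stays above $\mu_0$ on $\partial Z$, so no body parametrised by a point of $\partial Z$ has position $e_0$. Therefore $e\circ T^k\circ\Sigma:\partial Z\to\R^d\setminus\{0\}$ has degree one. It follows that there is $p_k\in Z$ for which $T^k\Sigma(p_k)$ has position $e_0$. In particular,
\[
\varepsilon\leq\cJ_f(\Sigma(p_k))\leq\cJ_f(T\Sigma(p_k))\leq\dots\leq\cJ_f(T^k\Sigma(p_k))\leq\mu_0.
\]
One of the $k$ increments in this chain is at most $\mu_0/k$. So for some $j<k$ the body $K_k=T^j\Sigma(p_k)$ satisfies
\[
0\leq\cJ_f(TK_k)-\cJ_f(K_k)\leq\mu_0/k\quad\text{and}\quad\cJ_f(TK_k)\leq\mu_0<\mu_c.
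\]
This contradicts \eqref{eq:alt} and completes the proof.
\end{proof}

\subsection{Concluding remarks}

\begin{rmk}\label{rmk:sharp}
Since $\cA$ is invariant under translations, every solution of \eqref{eq:main} satisfies $\int_K\partial_if\,dx=0$ for all $i$. Hence there is no solution for $f=2+\tanh x_1$, although this function lies between two positive constants. So the existence of the limit cannot be dropped. There is no solution for a constant $f\leq0$ either, by Theorem \ref{thm:classical}(ii).
\end{rmk}

\begin{rmk}
Suppose $f$ is invariant under a subgroup of $\mathrm{O}(n+1)$ acting irreducibly on $\R^{n+1}$. Then it suffices to assume $\liminf_{|x|\to\infty}f>0$. Indeed, invariant bodies have position $e_0$, and for an invariant truncation $\tilde f$ the ascent map preserves invariance, because the maximiser of $\cF$ is unique. The proof for $c=+\infty$, applied to invariant bodies, yields an invariant solution.
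\end{rmk}

\begin{rmk}
We do not know which positive functions tending to zero at infinity admit a solution. It would also be interesting to know whether there are at least two solutions when $c$ is finite and $f-c$ changes sign.
\end{rmk}

\end{document}
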